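\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\pf}{\noindent\emph{Proof:} }

\begin{document}
\title{Closed hyperbolic 3-manifolds of volume at most 1.1}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The volumes of closed orientable hyperbolic 3-manifolds form a well-ordered set, but very few of its initial terms have been determined. Gabai, Meyerhoff, and Milley (\cite{gmm}, \cite{mil}) proved that the Weeks manifold is the only such manifold of volume at most $0.943$. The strongest result since then is the following, from \cite{ghmty}. Here and below all manifolds are orientable.

\begin{theorem}(Gabai, Haraway, Meyerhoff, N.~Thurston, and Yarmola)
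\begin{itemize}
\item The cusped hyperbolic 3-manifolds of volume at most $3.07$ are m003, m004, m006, m007, m009, m010, m011, m015, m016, m017, m019, m022, m023, and m026.
\item The closed hyperbolic 3-manifolds of volume at most $1.01749$ are the Weeks manifold, the Meyerhoff manifold, and Vol3.
\end{itemize}
\label{thrm:old}
\end{theorem}

These three closed manifolds have volumes $0.9427\ldots$, $0.9813\ldots$, and $1.0149\ldots$\,. The next known one is $\mathrm{Vol4}=\mathrm{m003}(-4,3)$, of volume $1.2637\ldots$\,. The second part of the theorem is deduced from the first by drilling out a geodesic, which multiplies volume by less than $3.0177$. That constant, from \cite{acs}, combines an inequality of Agol and Dunfield (\cite{ast}) with Przeworski's bound on the density of tube packings (\cite{prz}). We improve both ingredients, and obtain:

\begin{theorem}
If $N$ is a closed hyperbolic 3-manifold with $\Vol(N)\le 1.1$, then $N$ is the Weeks manifold, the Meyerhoff manifold, or Vol3.
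\label{thrm:main}
\end{theorem}

\begin{theorem}
If $N$ is a closed hyperbolic 3-manifold with $\Vol(N)\le 1.27$ which contains a closed geodesic of length at most $0.8$, then $N$ is the Weeks manifold, the Meyerhoff manifold, or Vol4.
\label{thrm:four}
\end{theorem}

Both are consequences of the next two results.

\begin{theorem}
Let $\gamma$ be a closed geodesic of length $L$ in a closed hyperbolic 3-manifold $N$, with an embedded open tube of radius $\log(3)/2$. Then the complete hyperbolic structure on $M=N-\gamma$ satisfies
\[
\Vol(M)\le 2.79\Vol(N)\qquad\text{and}\qquad \Vol(M)\le\Vol(N)+\tfrac{17}{24}\pi L .
\]
\label{thrm:drill}
\end{theorem}

\begin{theorem}
A closed hyperbolic Dehn filling of one of the fourteen cusped manifolds of Theorem \ref{thrm:old} has volume greater than $1.27$, unless it is the Weeks manifold, the Meyerhoff manifold, Vol3, or Vol4.
\label{thrm:fill}
\end{theorem}

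Indeed, every $N$ other than Vol3 contains a geodesic with a tube of radius $\log(3)/2$ (\cite{gt}), and $2.79\cdot 1.1<3.07$. This gives Theorem \ref{thrm:main}. A shortest geodesic of length less than $0.83$ always has such a tube (\cite{gmt}), and $1.27+\frac{17}{24}\pi\cdot 0.8<3.07$. This gives Theorem \ref{thrm:four}.

We do not prove that Vol4 is the fourth smallest closed manifold. Our results show that any other candidate has volume greater than $1.1$ and systole greater than $0.8$. To finish by this method one would need about $2.42$ in place of $2.79$.

Section 2 bounds the volume lying outside the tube, and section 3 uses this to prove Theorem \ref{thrm:drill}. Section 4 gives a lower bound for the volume of a Dehn filling which needs no positively oriented solution of the gluing equations, and section 5 applies it to prove Theorem \ref{thrm:fill}. The cited results rely on computers, but no new computer search is needed here: the numerical work consists of evaluating elementary functions and the Lobachevsky function at points listed in the text.

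\section{Tube packing bounds}

Let $N$ and $\gamma$ be as in Theorem \ref{thrm:drill} and put $R=\log(3)/2$, so that $\sinh^2R=1/3$ and $\cosh 2R=5/3$. Take cylindrical coordinates $(r,\theta,z)$ about $\gamma$. The pairs $(\theta,z)$ form a torus of area $2\pi L$, and $\langle\,\cdot\,\rangle$ will denote the mean over this torus. Let $\rho(\theta,z)\ge R$ be the distance from $\gamma$ to its cut locus along the normal geodesic $(\theta,z)$, and put $s=\sinh^2\rho$. Then
\[
\Vol(N)=\pi L\langle s\rangle .
\]

\begin{proposition}
Let $g(s)=s-\frac19(s-\frac49)_+-0.39$. Then $\langle g(s)\rangle\ge0$.
\label{prop:pack}
\end{proposition}

In particular the tube of radius $R$ has density less than $0.855$; the bound used in \cite{acs} is $0.91$.

Let $A_0$ and $A_1$ be oriented lifts of $\gamma$ at complex distance $D$, so that $\operatorname{Re}D\ge 2R$. Let $x$ be a point at the same distance $\rho$ from both, other than the midpoint of their common perpendicular. At $x$ let $n_j$ be the unit vector pointing toward $A_j$, and let $a_j$ be the direction of $A_j$, transported to $x$ along the perpendicular. Let $\pi-2\alpha$ be the angle between $n_0$ and $n_1$, let $m$ be the unit vector along $n_0\times n_1$, and write $a_j=\cos\psi_j\,m+\sin\psi_j\,m\times n_j$. Put
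\[
\sigma=\psi_0+\psi_1,\quad \delta=\psi_0-\psi_1,\quad k=\cos\sigma\cos\delta,\quad c=\cosh2\rho=1+2s .
\]
In $\mathfrak{sl}_2(\mathbb C)=T_x\mathbb H^3\otimes\mathbb C$, with its complex bilinear form, $A_j$ is represented by the unit vector
\[
X_j=\cosh\rho\;a_j+i\sinh\rho\;n_j\times a_j=\cos\omega_j\,m+\sin\omega_j\,m\times n_j,
\qquad\omega_j=\psi_j-i\rho .
\]
Since $X_0\cdot X_1=\cosh D$, we get
\begin{equation}
Z:=\cosh(2\rho+i\sigma)=\cos\delta+(\cosh D-\cos\delta)\sec^2\alpha .
\label{eq:Z}
\end{equation}
Thus $(\delta,\alpha)$ determines $\rho$ and $\sigma$, and determines $(\psi_0,\psi_1)$ up to adding $\pi$ to both. So $x\mapsto(\delta,\alpha)$ is a two-to-one map from the punctured bisector onto $(\mathbb R/2\pi\mathbb Z)\times(0,\pi/2)$. Call the curves on which $\delta$ is constant \emph{rays}. Along a ray $Z$ runs over a half-line starting at $\cosh D$, and $c$ increases.

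\begin{lemma}
The following hold on the bisector.
\begin{enumerate}
\item The coordinates about $A_0$ satisfy $d\theta\,dz=d\rho\,d\delta/(c-k)$.
\item $\tan^2\alpha\le(3c-5)(5+3k)/16\le 3s-1$.
\item Along a ray, $dk/dc\le0.022$ and $(c-1)/(c-k)$ is non-decreasing.
\item If a third lift of $\gamma$ comes within distance $\rho$ of $x$, then
\[
s\ge s_1(k):=\frac13+\frac{1}{3+3\sqrt{(5+3k)/2}}\ \in\Big[\frac49,\frac12\Big].
\]
\end{enumerate}
\label{lem:bis}
\end{lemma}

\pf (1) The complex spherical triangle $X_0X_1m$ has one fixed side, and its other sides $\omega_0$, $\omega_1$ meet at the angle $\pi-2\alpha$. Its angle at $X_0$ is $w=\theta+iz$, up to signs and an additive constant. The first variation formula gives $d\omega_1=-\cos2\alpha\,d\omega_0\pm\sin2\alpha\sin\omega_0\,dw$, that is,
\[
\pm2\sin\omega_0\,dw=\cot\alpha\,(d\sigma-2i\,d\rho)-\tan\alpha\,d\delta .
\]
Hence $2|\sin\omega_0|^2d\theta\,dz=|1-\sigma_\delta\cot^2\alpha|\,d\rho\,d\delta$, where $\sigma_\delta$ is the derivative at fixed $\rho$. Differentiating (\ref{eq:Z}) and taking the component perpendicular to $Z-\cos\delta$ gives $\sigma_\delta\cot^2\alpha=-\sin\sigma\sin\delta/(c-k)$. Now use $2|\sin\omega_0|^2=c-\cos(\sigma+\delta)$.

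(2) The point $\cosh D$ is not inside the ellipse with semi-axes $5/3$ and $4/3$. With $t=\tan^2\alpha$ this reads
\[
\tfrac9{25}(c^2\cos^2\sigma+2ctk+t^2\cos^2\delta)+\tfrac9{16}(c^2-1)(1-\cos^2\sigma)\ge(1+t)^2 .
\]
As $c\ge5/3$, this remains true when $\cos^2\delta$ is raised to $1$ and $\cos^2\sigma$ is lowered to $k^2$. The resulting inequality factors as
\[
\big(16t-(3c-5)(5+3k)\big)\big(16t+(3c+5)(5-3k)\big)\le0 .
\]

(3) Differentiating (\ref{eq:Z}) at fixed $\delta$ gives
\[
\frac{dk}{dc}=\frac{\sin^2\sigma\,(k-c\cos^2\delta)}{(c^2-1)(c-k)} .
\]
If this is positive then $|\cos\delta|<1/c$, so $c-k>1$, while the numerator is at most $\sin^2\sigma\cos^2\sigma/(4c)\le1/(16c)$. This proves the upper bound. Also $dk/dc\ge-(1-k^2)/(c^2-1)$, so the logarithmic derivative of $c-k$ is at most $(c+k)/(c^2-1)\le1/(c-1)$.

(4) Choose a point $p$ on the third lift at distance exactly $\rho$ from $x$. The three angles between three vectors sum to at most $2\pi$, so the direction of $p$ makes an angle of at most $\pi/2+\alpha$ with some $n_j$. Since $p$ is at least $2R$ from $A_j$, the law of cosines gives $1+s+s\sin\alpha\ge5/3$. Put $y=6s-2=3c-5$; we may assume $y<2$. Then $\tan^2\alpha\ge(2-y)^2/(8y)$, and comparison with (2) gives $(2-y)/y\le\sqrt{(5+3k)/2}$.\qed

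\medskip
\noindent\emph{Proof of Proposition \ref{prop:pack}:} Define
\[
j(k)=\int_R^{\rho_1}\frac{g(\sinh^2r)}{\sinh^2r}\,dr,\qquad\text{where }\sinh^2\rho_1=s_1(k).
\]
We claim that
\begin{equation}
j(\kappa+0.005)\ge-0.0014\,(\kappa-0.003)(1.78-\kappa)\qquad(-1\le\kappa\le1).
\label{eq:j}
\end{equation}
The function $s_1$ is convex, and $dj/ds_1=\frac12g(s_1)s_1^{-3/2}(1+s_1)^{-1/2}$ is positive and increasing on $[0.4,0.5]$. So $j$ is convex. The integral is elementary, and to within $0.1$ we have:
\[
\begin{array}{c|ccc}
k&-5/8&-1/6&1\\\hline
10^6j(k)&2354.0&844.9&-1078.5\\
10^6j'(k)&-4243.9&-2562.4&-1061.7
\end{array}
\]
Replace $j$ by these three tangent lines for $\kappa$ in $[-1,-\frac12]$, $[-\frac12,\frac14]$, and $[\frac14,1]$ respectively. The resulting inequalities hold at the endpoints of the intervals. The right side of (\ref{eq:j}) is convex, so the claim follows.

Now fix $A_0$, and take one $A_1$ from each orbit, under the stabilizer of $A_0$, of lifts with $\cosh\operatorname{Re}D<1.78$. Consider a ray in the bisector. Let $\kappa$ be the value of $k$ at the point where $c=1.78$, which is where $g(s)$ changes sign. By Lemma \ref{lem:bis}(3) we have $k\le\kappa+0.005$ for $1.78\le c\le2$. By (4), the initial segment of the ray on which $s<s_1(\kappa+0.005)$ is closer to $A_0$ and $A_1$ than to any other lift. These segments therefore project disjointly to the torus, and up to measure zero they cover the set where $g(s)<0$.

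The weight $1/(c-k)$ is the product of $1/(2s)$ and the non-decreasing function in (3). So the integral along one segment satisfies
\[
\int\frac{g(s)\,d\rho}{c-k}\ \ge\ \frac{0.39}{1.78-\kappa}\,j(\kappa+0.005)\ \ge\ -0.39\cdot0.0014\,(\kappa-0.003).
\]
By (3) again, $\kappa-0.003$ is at most the initial value of $k$ on the ray, namely $\cos(\operatorname{Im}D)\cos\delta$. This has mean zero in $\delta$. By (1), each bisector thus makes a non-negative contribution to $\langle g(s)\rangle$.\qed

\section{Drilling bounds}

Agol and Dunfield replace the tube by a cusp and then rescale the whole manifold. Viaggi (\cite{via}) showed that the Yamabe invariant and H\"older's inequality make the rescaling unnecessary. We use that idea in the following form, where $v_3=1.0149\ldots$ is the volume of the regular ideal tetrahedron and $\|\cdot\|$ is the Gromov norm.

\begin{lemma}
Let $Y$ be a closed Riemannian 3-manifold and $f$ a bounded measurable function such that $\int(8|\nabla u|^2+\Scal u^2)\ge-6\int fu^2$ for all smooth $u$. Then $v_3\|Y\|\le\int f_+^{3/2}$.
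\label{lem:yam}
\end{lemma}

\pf By Perelman's work (\cite[Theorem 3.1]{ast}), every metric on $Y$ with $\Scal\ge-6$ has volume at least $v_3\|Y\|$. If $\|Y\|>0$, the solution of the Yamabe problem therefore gives a conformal factor $u^4$ producing scalar curvature $-6$. Then $\int u^6\le\int fu^2\le(\int f_+^{3/2})^{2/3}(\int u^6)^{1/3}$, while $\int u^6\ge v_3\|Y\|$.\qed

\medskip
We gain more by changing the metric outside the tube as well.

\begin{proposition}
$\Vol(M)\le\pi L\langle\Psi(s)\rangle$, where
\[
\Psi(s)=\tfrac{25}{24}+0.79\,(s-\tfrac13)+0.21\,(s-\tfrac49)_+ .
\]
\label{prop:psi}
\end{proposition}

Theorem \ref{thrm:drill} follows from Propositions \ref{prop:pack} and \ref{prop:psi}, because $\Psi(s)\le2.79s-2g(s)$ and $\Psi(s)\le s+\frac{17}{24}$ for $s\ge\frac13$.

\medskip
\pf On the region $r<\rho(\theta,z)$ consider metrics
\[
dr^2+J(r)\,(e^{2\phi}d\theta^2+e^{-2\phi}dz^2),\qquad\phi=\phi(r,\theta,z),
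\]
which agree near the cut locus with the hyperbolic metric. The latter has $J=\frac12\sinh2r$ and $\phi=\phi_0(r):=\frac12\log\tanh r$. With $H=J'/J$ we have
\[
\Scal=2K-2H'-\tfrac32H^2-2\phi_r^2 .
\]
Here the Gauss curvature $K$ of a level torus is the divergence of the tangential field $J^{-1}(e^{-2\phi}\phi_\theta\partial_\theta-e^{2\phi}\phi_z\partial_z)$, whose length is that of the tangential gradient $\nabla_T\phi$. Integration by parts gives $\int(8|\nabla_Tu|^2+2Ku^2)\ge-\frac12\int|\nabla_T\phi|^2u^2$.

Next let $\lambda$ be a function which is Lipschitz along each normal geodesic, with $J\lambda$ vanishing at both ends. Expanding $(u_r+\lambda u)^2\ge0$ gives $\int u_r^2\ge\int((J\lambda)_r/J-\lambda^2)u^2$. So the integral inequality in Lemma \ref{lem:yam} holds with
\begin{equation}
f=f_0-\frac{4(J\lambda)_r}{3J}+\frac43\lambda^2,\qquad
f_0=\frac{H'}3+\frac{H^2}4+\frac{\phi_r^2}3+\frac{|\nabla_T\phi|^2}{12}.
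\label{eq:f}
\end{equation}

We now choose $J$, $\phi$, and $\lambda$, leaving smoothness and compactness to the end. Put $\epsilon=\min(s,\frac49)-\frac13\in[0,\frac19]$, and define $\rho'\le\rho$ by $\sinh^2\rho'=\frac13+\epsilon$. The quantity $a=\phi_0(\rho')-\phi_0(R)$ is concave in $\epsilon$ and satisfies
\[
0.467\,\epsilon\le a\le\min(\tfrac9{16}\epsilon,\ 0.052).
\]
Let $r$ run down to $-\infty$. For $r\le R$ take $J=\frac23e^{5(r-R)/2}$, and for $r\le\rho'$ take
\[
\phi=\phi_0(R)+a\chi(r),\qquad\chi(r)=\min(1,e^{4(r-R)}).
\]
Elsewhere leave $J$ and $\phi$ unchanged. This defines a complete metric on $M$. Along each normal geodesic put $v=\int_{-\infty}^r2J\,dr$. The volume element is $\frac12dv\,d\theta\,dz$, and $v(R)=\frac8{15}$, $v(\rho')=\frac8{15}+\epsilon$.

We estimate $\int f_0\,dv$ over $r\le\rho'$. The first two terms of $f_0$ sum to $\frac{25}{16}$ for $r<R$ and to $1-1/(3\sinh^22r)$ for $r>R$, so they contribute $\frac56+\epsilon-\frac a3$. The third contributes $\frac{128}{189}a^2\le0.02\epsilon$. For the fourth, note that the cut locus meets the level torus at the angle $\alpha$ of section 2, and that $\phi$ differs from $\phi_0(\rho')$ by at most $a$. Where $s<\frac49$, Lemma \ref{lem:bis}(2) therefore gives
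\[
J|\nabla_T\phi|^2\le\chi^2e^{2a}\frac{\tan^2\alpha}{2\sinh2\rho}=\chi^2\frac{\tan^2\alpha}{2\cosh^2\rho}\le\frac98\epsilon\chi^2 ,
\]
and almost everywhere else $\nabla_T\phi=0$. Since $\int2\chi^2dr\le0.402$, the fourth term contributes at most $0.038\epsilon$. In total $\int f_0\,dv\le\frac56+0.903\epsilon$.

Let $\bar f$ be the mean of $f_0$ over $r\le\rho'$ with respect to $dv$. Define $\lambda$ by $2J\lambda=\frac34\int_{-\infty}^r(f_0-\bar f)\,dv$ for $r\le\rho'$, and by $\lambda=0$ beyond. On $[R,\rho']$ both $f_0$ and $\bar f$ lie in $[\frac{13}{16},\frac{25}{16}]$, so integrating backward from $\rho'$ gives $|\lambda|\le\frac{27}{64}\epsilon$. We also get $0\le\frac{25}{16}-\bar f\le\frac34\epsilon/v(R)$. For $r\le R$ we have $2J=\frac52v$, and our bounds on the last two terms of $f_0$ increase with $r$, so
\[
|\lambda|\le\tfrac3{10}(0.75+0.058)\,\epsilon/v(R).
\]
Thus $|\lambda|\le\epsilon/2$ everywhere. It follows that $0\le f\le\bar f+\epsilon^2/3$ for $r\le\rho'$, and that
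\[
\int_{r\le\rho'}f^{3/2}dv\le\frac{(\frac56+0.927\epsilon)^{3/2}}{(\frac8{15}+\epsilon)^{1/2}}\le\frac{25}{24}+0.79\epsilon .
\]
For the last step, the middle expression is convex in $\epsilon$, so it suffices to check $\epsilon=0$ and $\epsilon=\frac19$. For $r>\rho'$ we have $f=1$. Hence $\int_Mf^{3/2}\le\pi L\langle\Psi(s)\rangle$.

Finally, far down the cusp, use an interval of unit length to make $J$ and $\phi$ constant and $\lambda$ zero; then cut there and double. This keeps $f$ bounded and changes it only on a set of arbitrarily small volume. The double $Y$ has $v_3\|Y\|=2\Vol(M)$. The function $J$ is $C^{1,1}$, while $\phi$ is Lipschitz and equals $\phi_0$ on the cut locus. So they can be approximated by smooth functions which give the hyperbolic metric near the cut locus, with all derivatives appearing in (\ref{eq:f}) bounded and converging almost everywhere. Lemma \ref{lem:yam} and dominated convergence complete the proof.\qed

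\section{Estimating volume from angle structures}

Let $C$ be the complement of the three-component chain link, with slopes as in \cite{mp}. Write
\[
W(r,r')=C(1,r-1,r'-1),\qquad P(r,r')=C(-4,r-1,r'-1),
\]
omitting $r'$ if the last cusp is unfilled. Both are symmetric in $r$ and $r'$. Here $W$ is the Whitehead link complement, on which the slopes $\infty$ and $0$ span a $1\times2$ rectangle. Its sister is $P$, on which they span a square, and $P(r)=P(-1/r)$. It is well known that the fourteen manifolds of Theorem \ref{thrm:old} are the fillings shown in figure 1, and that $P(2)=\mathrm{m003}$ and $P(1/3)=\mathrm{m006}$.

\begin{figure}[ht]
\begin{center}\small
\begin{tabular}{|l|l|c|l|l|}
\hline
filling&name&$n$&edge equations&$(A,B)$\\\hline
$W(\pm3)$&m004, m003&2&$Y=Z$&$(\xi,\,2\eta)$\\
$W(\pm1/2)$&m007, m006&3&$a=Y$, $2b=Y+Z$&$(\zeta-\eta,\,-2\eta)$\\
$W(\pm4)$&m009, m010&3&$a=\pi-Y$, $2b=Y+Z$&$(\xi,\,\eta-\zeta)$\\
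$W(\pm3/2)$&m015, m017&3&$a=Y$, $2b=X$&$(\xi,\,-2\eta)$\\
$W(\pm5)$&m023, m022&4&$x+2b+a'=2\pi$,&$(\xi,\,\xi+2\eta+a-a')$\\
&&&$x'+2b'+a=2\pi$,&\\
&&&$2Y+a+a'=2\pi$&\\\hline
$P(3)$&m011&3&$a=X-Y$, $2b=2Y-X$&$(\eta,\zeta)$\\
$P(2/3)$&m016&3&$a=Y$, $2b=Z$&$(\eta,\zeta)$\\
$P(3/2)$&m019&3&$a=X-Y$, $2c=Y$&$(\eta,\zeta)$\\
$P(1/4)$&m026&4&$a=Y$, $2c+a'=Y+Z$,&$(\eta,\zeta)$\\
&&&$a+2c'=2\pi$&\\\hline
\end{tabular}
\end{center}
\caption{Triangulations of the fourteen manifolds, with $n$ tetrahedra.}
\end{figure}

In the figure the tetrahedra have dihedral angles $(x,y,z)$, $(x',y',z')$, $(a,b,c)$, and $(a',b',c')$, each triple summing to $\pi$. We write
\[
(X,Y,Z)=(x+x',y+y',z+z'),\qquad(\xi,\eta,\zeta)=(x-x',y-y',z-z').
\]
Up to sign, the angular holonomy of the slope $p/q$ on the remaining cusp is
\[
h=\begin{cases}pA/2+qB&\text{on }W(r),\ r>0,\\ pB/2+qA&\text{on }W(r),\ r<0,\\ pA+qB&\text{on }P(r),\end{cases}
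\]
where in the last case slopes are labelled only up to a symmetry of the square.

These data are read off from the following triangulations. For $W(r)$ we use those of Gu\'eritaud and Schleimer (\cite{gs}). Each is a double cover of a layered solid torus (with a single core tetrahedron when $r=\pm4$), whose boundary consists of two squares which are glued to each other. The quantities $A$ and $B-A$ are the differences of the dihedral angles of the solid torus at the two sides of slope $0$ and at the two diagonals. For $r=\pm1/2$ and $\pm3/2$ we then perform one 3--2 move.

For $P(r)$, take an ideal pyramid with apex $0$ and base $1234$. Glue the face $012$ to $430$ and the face $023$ to $140$, and cut the pyramid into the tetrahedra $0123$ and $0341$. The angles $x,y,z$ lie on the edges $13,12,23$, and $x',y',z'$ lie on $13,34,41$. Attach a layered solid torus to the base, where $12$, $23$, and $13$ have slopes $0$, $\infty$, and $1$. The edge equations say that its dihedral angles there are $X-Y$, $Y$, and $Y+Z$.

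Call the first two tetrahedra \emph{paired}, and for $W(\pm5)$ call the last two paired as well. Inspection of figure 1 shows:
\begin{enumerate}
\item[(i)] Exchanging paired tetrahedra preserves the equations and negates $h$.
\item[(ii)] If $n\ge3$, the angles of any one tetrahedron can be varied freely among real solutions without changing $h$. (Vary paired tetrahedra equally.)
\item[(iii)] If $n\ge3$ and all tetrahedra but one have positive angles, then the angles of the remaining one are not $2\pi$ and two non-positive numbers.
\item[(iv)] If a solution of the complex gluing equations has parabolic or trivial peripheral holonomy, then paired tetrahedra have the same shape. (Note that $\xi$ is an integer combination of $A$ and $B$.)
\end{enumerate}

An \emph{angle structure} $\alpha$ is a positive solution of the equations. Its volume $V(\alpha)$ is the sum of $\Lambda(t)=-\int_0^t\log|2\sin u|\,du$ over all $3n$ angles. The next lemma is a special case, for Dehn fillings, of an inequality conjectured by Casson (see \cite{fg}).

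\begin{lemma}
Let $\alpha$ be an angle structure on one of these triangulations, with $V(\alpha)>v_3$ if $n\le3$ and $V(\alpha)>2v_3$ if $n=4$. If $N$ is a hyperbolic filling along a slope with $|h(\alpha)|\ge2\pi$, then $\Vol(N)\ge V(\alpha)$.
\label{lem:angle}
\end{lemma}

\pf By (i) and the concavity of $V$ we may assume $h(\alpha)=2\pi$. Maximize $V$ over the non-negative solutions with $h=2\pi$, and call the maximum $V_0$. We use two facts from the Casson--Rivin theory (\cite{fg}). First, at the maximum every tetrahedron which is \emph{degenerate} (has a zero angle) is \emph{flat} (has angles $\pi,0,0$). Second, the real parts of the logarithmic edge and filling equations are derivatives of $V$ in directions which preserve the linear equations. So an interior maximum solves the complex equations.

Suppose instead that some tetrahedron $\Delta$ is flat, so that $n\ge3$. Write its angles as $(\pi-\mu-\nu,\mu,\nu)$, and allow $\mu$ and $\nu$ to be negative. Let $G(\mu,\nu)$ be the greatest total volume of the other tetrahedra, whose angles are still required to be non-negative. This is a continuous concave function on a polygon. Put
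\[
F=G+\Lambda(\mu)+\Lambda(\nu)-\Lambda(\mu+\nu),\qquad Q=\{\mu,\nu\le0,\ \mu+\nu\ge-\pi\}.
\]
On $Q$ the volume of $\Delta$ is non-positive, so the hypothesis on $V(\alpha)$ gives:
\begin{itemize}
\item[$(*)$] At a point of $Q$ with $F\ge V_0$, no tetrahedron other than $\Delta$ is degenerate.
\end{itemize}
By (ii) and strict concavity, $G$ is smooth near such points. Write $\nabla G(0,0)=(\log\ell_1,\log\ell_2)$. Uniformly for $0\le t\le1$, and for $\epsilon$ of either sign,
\[
F(\epsilon t,\epsilon(1-t))=V_0+\epsilon\Big(t\log\frac{\ell_1}t+(1-t)\log\frac{\ell_2}{1-t}\Big)+O(\epsilon^2).
\]
The maximum of the bracket is $\log(\ell_1+\ell_2)$, so $\ell_1+\ell_2\le1$. If equality holds, give $\Delta$ the real shape of a flat triangle with sides $1,\ell_1,\ell_2$. The critical point equations hold with these lengths in place of the sines of its angles, so again the complex equations are solved.

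If $\ell_1+\ell_2<1$, then $F\ge V_1$, for some $V_1>V_0$, on a short segment in $Q$ joining the sides $\mu=0$ and $\nu=0$. The compact set $S=Q\cap\{F\ge V_1\}$ misses the origin, and by (iii) it misses the third side of $Q$. Near the side $\mu=0$ we have $F_\mu\to+\infty$ on $S$ while $F_\nu$ stays bounded, and symmetrically near $\nu=0$. Suppose $F$ had no critical point in $S\cap\operatorname{int}Q$. Then the upward gradient flow would carry every point of the segment to one of these two sides, and the side reached would be locally constant. This is impossible, as the segment is connected. So there is a critical point, and it gives a solution in which $\Delta$ is negatively oriented.

In every case we have a solution of the edge and filling equations with $h=2\pi$, with volume at least $V(\alpha)$, and with at most one tetrahedron not positively oriented. Its peripheral holonomy is neither parabolic nor trivial, since otherwise (iv) would give $h=0$. So the filling slope has trivial holonomy, and we obtain a representation of $\pi_1(N)$ of volume at least $V(\alpha)$. No such representation has volume greater than $\Vol(N)$ (see \cite{fra}).\qed

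\section{Enumerating the fillings}

Call a slope on $W$ \emph{short} if it is $\infty$ or an integer between $-3$ and $3$, and call a slope $p/q$ on $P$ \emph{short} if $p^2+q^2\le5$. By \cite[Theorems 1.2 and 1.3]{mp}, a closed filling of $W$ or $P$ which uses a short slope is either non-hyperbolic or a filling of m003 or m004.

Figure 2 lists angle structures, in degrees; when $n=3$ the last tetrahedron is determined by figure 1. Each satisfies the volume hypothesis of Lemma \ref{lem:angle}. Say that a slope is \emph{covered} if $|h|\ge360^\circ$ for one of them. A hyperbolic filling along a covered slope has volume greater than $1.27$.

\begin{figure}[ht]
\begin{center}\small
\begin{tabular}{|l|l|c|c|}
\hline
&angles&$(A,B)$&$V>$\\\hline
$W(\pm3)$&(25,70,85), (135,30,15)&$(-110,80)$&1.27\\
&(25,85,70), (135,15,30)&$(-110,140)$&1.27\\
&(40,115,25), (40,25,115)&$(0,180)$&1.39\\\hline
$W(\pm1/2)$&(50,85,45), (170,5,5)&$(-40,-160)$&1.77\\
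&(10,45,125), (170,5,5)&$(80,-80)$&1.46\\
&(20,10,150), (130,40,10)&$(170,60)$&1.49\\
&(150,5,25), (70,85,25)&$(80,160)$&1.73\\\hline
$W(\pm4)$&(50,120,10), (50,30,100)&$(0,180)$&1.81\\
&(15,140,25), (165,5,10)&$(-150,120)$&1.49\\
&(15,50,115), (75,100,5)&$(-60,-160)$&1.34\\
&(10,105,65), (170,5,5)&$(-160,40)$&1.30\\\hline
$W(\pm3/2)$&(10,5,165), (110,65,5)&$(-100,120)$&1.45\\
&(15,65,100), (165,5,10)&$(-150,-120)$&1.47\\\hline
$W(\pm5)$&(60,110,10), (60,30,90), (40,130,10), (40,130,10)&$(0,160)$&2.14\\
&(160,10,10), (40,115,25), (70,80,30), (40,125,15)&$(120,-60)$&2.33\\
&(145,30,5), (25,95,60), (75,90,15), (35,130,15)&$(120,30)$&2.14\\\hline
$P(3)$,&(70,100,10), (70,10,100)&$(90,-90)$&1.52\\
$P(2/3)$,&(20,120,40), (160,10,10)&$(110,30)$&1.43\\
$P(3/2)$&(10,45,125), (130,45,5)&$(0,120)$&1.37\\\hline
$P(1/4)$&(55,95,30), (145,5,30), (100,15,65), (30,20,130)&$(90,0)$&2.23\\
&(50,30,100), (140,30,10), (60,45,75), (20,10,150)&$(0,90)$&2.49\\\hline
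\end{tabular}
\end{center}
\caption{Angle structures. Each row applies to every manifold in its block.}
\end{figure}

\medskip
\noindent\emph{Proof of Theorem \ref{thrm:fill}:} We begin with the two smallest manifolds. On $\mathrm{m004}=W(3)$ the uncovered slopes are $\infty$ and the integers from $-3$ to $7$. These are the ten exceptional slopes of the figure-eight knot and the two slopes which give the Meyerhoff manifold.

On $\mathrm{m003}=W(-3)$ the holonomies $h$ are the primitive combinations $k\eta+l\zeta$. Up to sign and exchange of $k$ and $l$, the uncovered ones are
\[
(1,0),\ (1,\pm1),\ (1,\pm2),\ (1,3),\ (2,3),\ (1,4),
\]
which makes fourteen slopes. By \cite{mp}, m003 has eight exceptional slopes, and a symmetry which fixes no other slope. The Weeks manifold, the Meyerhoff manifold, and Vol4 are fillings of m003, so each arises at least twice. This accounts for all fourteen.

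For the other fillings of $W$, the slopes which are neither short nor covered are as follows:
\[
\begin{array}{l|l||l|l}
W(\pm1/2)&-4,\ -1/2,\ -3/2&W(3/2)&-4,\ \pm1/2\\
W(4)&4&W(-3/2)&-4,\ -1/2\\
W(-4)&1/2&W(5)&\pm4,\ \pm1/2,\ \pm3/2,\ 5\\
&&W(-5)&\pm4,\ \pm1/2,\ \pm3/2
\end{array}
\]
Since $W(r,r')=W(r',r)$, only five closed manifolds are left.

\begin{itemize}
\item $W(4,4)=C(1,3,3)$ and $W(-1/2,-3/2)=C(1,-3/2,-5/2)$ are not hyperbolic, by \cite[Theorem 1.3]{mp}.

\item $W(-1/2,-1/2)$ is a filling of $C(-3/2,-3/2)=C(-4,1)=\mathrm{m003}$, again by \cite{mp}.

\item For $W(5,5)$ use the angle structure
\[
(175,4,1),\ (27,109,44),\ (93,72,15),\ (41,120,19),
\]
which has $h=360^\circ$ and $V=2.008\ldots$\,. This is less than $2v_3$, but the proof of Lemma \ref{lem:angle} goes through once $(*)$ is verified. Given the edge equations, the condition $h=360^\circ$ reads
\[
7(x-x')=8y'+4a' .
\]
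In a non-negative solution, if any angle other than $x$ equals $180^\circ$, then the equations force three tetrahedra to be degenerate. So $\Delta$ is the first tetrahedron, and $y,z\le0$ on $Q$. If $(*)$ fails, two of the other tetrahedra have total volume greater than $2$. A tetrahedron with an angle $t$ has volume at most $2\Lambda(t/2)$, so all six of their angles are within $19^\circ$ of $60^\circ$.

If they are the second and third, then $b'\ge101^\circ$, so $a'\le79^\circ$ and $y>0$. If they are the third and fourth, then $x'\ge123^\circ$ and $y'\ge101^\circ$. If they are the second and fourth, then $b\le180^\circ-a$ gives $x\ge720^\circ-2x'-4b'-a'$. Hence $21x'+8y'+11a'+28b'\ge5040^\circ$, whereas the left side is at most $68\cdot60^\circ+49\cdot19^\circ=5011^\circ$. Each case is a contradiction, so $\Vol(W(5,5))>2$.

\item $W(1/2,-4)$ is Vol3, because Vol3 is a filling of m007 and every other slope has now been accounted for.
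\end{itemize}

On $P(3)$, $P(2/3)$, and $P(3/2)$ every slope which is not short is covered. On $P(1/4)$ the slopes which are neither short nor covered have $p^2+q^2=10$ or $13$. By the symmetry between the cusps of $P$, they give fillings of m006, m011, m016, or m019, all of which have been treated.\qed

\end{document}
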